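\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cthm}{Theorem}
\renewcommand{\thecthm}{\Alph{cthm}}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Kdim}{Kdim}
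\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Krull dimension of quaternionic Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ardakov and Brown conjectured that the Krull dimension of the Iwasawa algebra $\F_p[[G]]$ of a compact $p$-adic analytic group is the maximal length $\lambda(\g)$ of a chain of subalgebras in its Lie algebra. We disprove this conjecture for every prime $p$. If $G$ is the norm one group of the quaternion division algebra over $\Q_p$, then $\lambda(\g)=2$, and we prove that the Krull dimension is $3$. The additional chains of submodules are constructed from two commuting Hecke operators. We deduce that the Krull dimension equals $\dim(G)$ whenever all simple factors of $\g/\rad(\g)$ have dimension three, and in particular whenever $\dim(G)\leq 5$. As a further application, we show that the Krull dimension exceeds $\lambda(\g)$ by arbitrarily large amounts for absolutely simple $\g$.
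\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a compact $p$-adic analytic group. Its Iwasawa algebras $\Lambda_G=\Z_p[[G]]$ and $\Omega_G=\F_p[[G]]$ are noetherian rings whose modules occur throughout noncommutative Iwasawa theory and the $p$-adic Langlands programme. Homologically they behave like power series rings: when $G$ is uniform, $\Omega_G$ is a local domain of global dimension $\dim(G)$. Their lattices of one-sided ideals are much less well understood.

The basic measure of the size of such a lattice is the Krull dimension of Gabriel and Rentschler. For a commutative regular local ring it agrees with the global dimension, but for noncommutative rings it is often smaller. For instance, Levasseur~\cite{Lev} proved that the Krull dimension of the enveloping algebra of a complex semisimple Lie algebra is the dimension of a Borel subalgebra.

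The corresponding problem for Iwasawa algebras was first studied by Ardakov~\cite{Ard}. Let $\g$ be the $\Q_p$-Lie algebra of $G$, and let $\lambda(\g)$ be the largest $n$ for which there is a chain of subalgebras $0=\g_0\subsetneq\dots\subsetneq\g_n=\g$. By inducing modules from closed subgroups, he proved that
\[
\lambda(\g)\leq\Kdim(\Omega_G)\leq\dim(G).
\]
The conjecture of Ardakov and Brown is that the lower bound is always the correct value:
\begin{equation}\label{eq:conj}
\Kdim(\Omega_G)=\lambda(\g).
\end{equation}
See the survey~\cite{AB}, and~\cite[Section 8]{Tim} for a recent account. The two bounds coincide when $\g$ is solvable or $\g=\fsl_2(\Q_p)$, so the conjecture holds in these cases. Further progress has come from lowering the upper bound. Ardakov~\cite{Ard} did this for split simple Lie algebras other than $\fsl_2(\Q_p)$ when $p\geq5$. Timmins~\cite{Tim} did so for split simple Lie algebras over proper finite extensions of $\Q_p$, and thereby verified~\eqref{eq:conj} in a six-dimensional case.

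In this paper we show that the conjecture is false. Throughout, $p$ is an arbitrary prime, $D$ is the quaternion division algebra over $\Q_p$, and $\fsl_1(D)$ is the three-dimensional Lie algebra of its elements of reduced trace zero. Our main result is proved as Theorem~\ref{thm:main}.

\begin{cthm}\label{thmA}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g=\fsl_1(D)$. Then $\Kdim(\Omega_G)=3$, whereas $\lambda(\g)=2$.
\end{cthm}

The proof occupies Sections~\ref{sec:criterion} and~\ref{sec:hecke}. Since $G$ has too few subgroups, we obtain chains of submodules from endomorphisms instead. In Section~\ref{sec:criterion} we reduce the theorem to finding two commuting matrices $x$ and $y$ over $\Lambda_G$ with the following properties: $x$ is injective, and $y$ has infinitely many eigenvalues on the kernels of $x$ in finite-dimensional representations of $G$. In Section~\ref{sec:hecke} we show that two Hecke operators for a definite quaternion algebra over $\Q$ have these properties.

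The principle that Hecke operators should form regular sequences on completed homology comes from the $p$-adic Langlands programme, see Calegari--Emerton~\cite{CE} and Gee--Newton~\cite{GN}. The closest results in that direction are those of Pa\v{s}k\=unas~\cite{Pas} and Hu--Wang~\cite{HW}. They bound the canonical dimension of Hecke eigenspaces for $D^\times$, under hypotheses on $p$ and on a residual Galois representation. For the primes they cover, these deep theorems should give another route to Theorem~\ref{thmA}, although to our knowledge this consequence has not been drawn. We do not use them. Our argument needs no Galois representations, and its arithmetic input is classical: the compactness of an adelic quotient, the existence of inert primes, and Hilbert reciprocity.

Theorem~\ref{thmA} determines the Krull dimension for a larger class of groups. The following is Theorem~\ref{thm:dimension} below.

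\begin{cthm}\label{thmB}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g$, and suppose that $\g/\rad(\g)\cong\fsl_2(\Q_p)^{a}\oplus\fsl_1(D)^{e}$ for some $a,e\geq0$. Then
\[
\Kdim(\Omega_G)=\dim(G)=\lambda(\g)+e.
\]
In particular, $\Kdim(\Omega_G)=\dim(G)$ whenever $\dim(G)\leq5$.
\end{cthm}

One might hope that~\eqref{eq:conj} survives for simple Lie algebras of larger dimension, at least up to a bounded error. Our last result, which combines Theorem~\ref{thm:kernel} and Example~\ref{ex:slm}, rules this out.

\begin{cthm}\label{thmC}
Let $G$ be a compact $p$-adic analytic group whose Lie algebra $\g$ is semisimple with anisotropic kernel $\fsl_1(D)^e$. Then $\Kdim(\Omega_G)\geq\lambda(\g)+e$. In particular, for the absolutely simple Lie algebra $\g=\fsl_m(D)$ we have
\[
\lambda(\g)=2m^2+2m-2\quad\text{and}\quad\Kdim(\Omega_G)\geq 2m^2+3m-2.
\]
\end{cthm}

The last bound equals $\lambda(\fsl_{2m}(\Q_p))$, the value which~\eqref{eq:conj} predicts for the split form. We do not decide the conjecture for split or quasi-split Lie algebras. A possible correction in the general case is discussed in Remark~\ref{rem:open}.

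\section{Krull dimension over Iwasawa algebras}\label{sec:prelim}
\subsection{Setup and conventions}
Modules are left modules, and Lie algebras are finite-dimensional over $\Q_p$. We use the following standard facts about a compact $p$-adic analytic group $G$, for which we refer to~\cite{Laz,Bru,DDMS,AB}.
\begin{itemize}
\item[(I1)] The rings $\Lambda_G$ and $\Omega_G=\Lambda_G/p\Lambda_G$ are noetherian. A finitely generated $\Lambda_G$-module is naturally an abelian pro-$p$ group with a continuous action of $\Lambda_G$, and all of its submodules are closed.
\item[(I2)] If $H\leq G$ is closed, then $\Omega_G$ is flat as a right $\Omega_H$-module, and $\Omega_G\otimes_{\Omega_H}\F_p\cong\F_p[[G/H]]$.
\item[(I3)] The group $G$ has an open uniform subgroup. Suppose that $G$ is itself uniform, of dimension $d$. Then it is a torsion-free pro-$p$ group with topological generators $g_1,\dots,g_d$. The subgroups $G_n=G^{p^n}$ are open and normal of index $p^{dn}$, and have trivial intersection. The ring $\Omega_G$ is local with residue field $\F_p$, and the powers of its maximal ideal define its topology. The associated graded ring is $\F_p[X_1,\dots,X_d]$, where $X_i$ is the symbol of $g_i-1$.
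\item[(I4)] Groups with isomorphic Lie algebras have isomorphic open subgroups. Every pair of Lie algebras $\h\subseteq\g$ arises from a uniform group $G$ and a closed uniform subgroup $H$. If $\h$ is an ideal, we may take $H$ to be normal, and then $G/H$ has Lie algebra $\g/\h$.
\end{itemize}

By a \emph{representation} of $G$ we mean a continuous representation on a finite-dimensional vector space $V$ over a finite extension $E\subseteq\Qbar$ of $\Q_p$. Such a $V$ contains a $G$-stable lattice, and so is a $\Lambda_G$-module. We write $\chi_V$ for its character. If $N$ is a finitely generated $\Lambda_G$-module, then $\Hom_{\Lambda_G}(N,V)$ is a finite-dimensional $E$-vector space, on which endomorphisms of $N$ act by precomposition. Eigenvalues are always taken in $\Qbar$.

\subsection{Krull dimension}
Our reference for Krull dimension is~\cite[Chapter 6]{MR}. For a noetherian module $M$, we have $\Kdim(M)\geq0$ if and only if $M\neq0$. For $n\geq1$, we have $\Kdim(M)\geq n$ if and only if some descending chain of submodules of $M$ has infinitely many factors of Krull dimension at least $n-1$. Krull dimension does not increase on passing to subquotients or finite direct powers. More generally, a strictly increasing map from the submodule lattice of $M$ to that of $M'$ gives $\Kdim(M)\leq\Kdim(M')$.

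If $G$ is uniform, then $\Omega_G$-modules of finite length are finite. Hence every infinite finitely generated $\Omega_G$-module has Krull dimension at least one.

\begin{lem}\label{lem:endo}
Let $z$ be an injective endomorphism of a noetherian module $M$, and let $n\geq0$. If $\Kdim(M/zM)\geq n$, then $\Kdim(M)\geq n+1$.
\end{lem}
\begin{proof}
Every factor of the chain $M\supseteq zM\supseteq z^2M\supseteq\cdots$ is isomorphic to $M/zM$.
\end{proof}

The next two lemmas follow Ardakov's arguments in~\cite{Ard}, and the comparison of $\Lambda_G$ with $\Omega_G$ goes back to Walker~\cite{Wal}. We include the short proofs.

\begin{lem}\label{lem:basic}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g$.
\begin{itemize}
\item[(i)] The number $\kappa(\g):=\Kdim(\Omega_G)$ depends only on $\g$, and $\kappa(\g)\leq\dim(\g)$.
\item[(ii)] We have $\Kdim(\Lambda_G)=\kappa(\g)+1$.
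\end{itemize}
\end{lem}
\begin{proof}
If $H\leq G$ is open, then $\Omega_G$ is free of finite rank over $\Omega_H$ on both sides. Extension of left ideals gives $\Kdim(\Omega_H)\leq\Kdim(\Omega_G)$, and restriction of scalars gives the reverse inequality. By (I4), $\kappa(\g)$ is well defined. Now suppose that $G$ is uniform. Since left ideals are closed, $I\mapsto\gr(I)$ is strictly increasing, so (I3) gives $\kappa(\g)\leq\dim(\g)$.

For (ii), the same argument applies to the $p$-adic filtration of $\Lambda_G$, whose graded ring is the polynomial ring $\Omega_G[T]$. This has Krull dimension $\kappa(\g)+1$ by~\cite[6.5.4]{MR}, which gives the upper bound. The lower bound is Lemma~\ref{lem:endo} with $z=p$.
\end{proof}

\begin{lem}\label{lem:sub}
Let $\h$ be a subalgebra of a Lie algebra $\g$.
\begin{itemize}
\item[(i)] If $\h\neq\g$, then $\kappa(\g)\geq\kappa(\h)+1$. In particular, $\kappa(\g)\geq\lambda(\g)$.
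\item[(ii)] If $\h$ is an ideal, then $\kappa(\g)\geq\kappa(\h)+\kappa(\g/\h)$ and $\lambda(\g)=\lambda(\h)+\lambda(\g/\h)$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $H\leq G$ as in (I4), and let $\beta$ be the Krull dimension of the $\Omega_G$-module $\F_p[[G/H]]$. We claim that if $M$ is a finitely generated $\Omega_H$-module with $\Kdim(M)\geq n\geq0$, then
\[
\Kdim(\Omega_G\otimes_{\Omega_H}M)\geq n+\beta.
\]
For $n=0$ this holds because $\F_p$ is a quotient of $M$. For $n\geq1$, take a descending chain in $M$ with infinitely many factors of Krull dimension at least $n-1$. Applying the exact functor $\Omega_G\otimes_{\Omega_H}-$ and the inductive hypothesis proves the claim.

Taking $M=\Omega_H$ gives $\kappa(\g)\geq\kappa(\h)+\beta$. If $\h\neq\g$ then $\F_p[[G/H]]$ is infinite, so $\beta\geq1$. If $\h$ is an ideal then $\beta=\kappa(\g/\h)$.

Finally, chains in an ideal $\h$ and in $\g/\h$ combine to give a chain in $\g$. Conversely, each step of a chain in $\g$ enlarges either the intersection with $\h$ or the image in $\g/\h$. This proves the formula for $\lambda$.
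\end{proof}

\section{Bounding Krull dimension using commuting endomorphisms}\label{sec:criterion}
The goal of this section is Corollary~\ref{cor:criterion}, a criterion for the inequality $\kappa(\g)\geq3$. Throughout the section, $G$ is a uniform group with semisimple Lie algebra $\g$, and $\Lambda=\Lambda_G$.

\begin{lem}\label{lem:weyl}
Let $L$ be a finitely generated $\Lambda$-module without $p$-torsion.
\begin{itemize}
\item[(i)] If $L[1/p]$ is finite-dimensional over $\Q_p$, then it is a semisimple $\Lambda[1/p]$-module.
\item[(ii)] If $L[1/p]$ is infinite-dimensional over $\Q_p$, then $\Kdim(L)\geq2$.
\end{itemize}
\end{lem}
\begin{proof}
As a torsion-free abelian pro-$p$ group, $L$ is a product of copies of $\Z_p$.

In case (i) the product is finite, so $V=L[1/p]$ is a continuous, hence analytic, representation of $G$. Its $\Lambda[1/p]$-submodules are exactly its $G$-stable subspaces. By Weyl's theorem, such a subspace has a $\g$-stable complement. The corresponding projection commutes with an open subgroup of $G$, and averaging it over the cosets of that subgroup gives a $G$-stable complement.

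In case (ii) the product is infinite. Then $L/pL$ is infinite, so $\Kdim(L/pL)\geq1$, and we apply Lemma~\ref{lem:endo} with $z=p$.
\end{proof}

\begin{prop}\label{prop:eigen}
Let $y$ be an endomorphism of a finitely generated $\Lambda$-module $N$. Suppose that $y$ has infinitely many distinct eigenvalues on the spaces $\Hom_\Lambda(N,V)$, as $V$ ranges over the representations of $G$. Then $\Kdim(N)\geq3$.
\end{prop}
\begin{proof}
Let $N_0\subseteq N$ consist of the elements killed by $g(y)$ for some non-zero $g\in\Z_p[T]$. This is a $\Lambda$-submodule, so it is finitely generated, and a single non-zero $g$ satisfies $g(y)N_0=0$. Every non-zero polynomial in $y$ acts injectively on $N'=N/N_0$.

Choose a representation $V$ and an eigenvalue $c$ of $y$ on $\Hom_\Lambda(N,V)$ such that $g(c)\neq0$. Let $f\in\Z_p[T]$ be a non-zero scalar multiple of the minimal polynomial of $c$ over $\Q_p$, and set $z=f(y)$. Then $z$ is singular on $\Hom_\Lambda(N,V)$, so there is a non-zero $\varphi\colon N\to V$ with $\varphi\circ z=0$. Since $f$ and $g$ are coprime over $\Q_p$, the ideal $(f,g)$ of $\Z_p[T]$ contains a power of $p$. It follows that $\varphi(N_0)=0$. Thus $\varphi$ factors through $N'/zN'$, and
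\[
C:=(N'/zN')[1/p]\neq0.
\]

We claim that $C$ is infinite-dimensional. Suppose otherwise, and let $C_0$ be a simple quotient of $C$. Since $z$ is injective on $N'$, the module $(N'/z^jN')[1/p]$ has a filtration with $j$ factors isomorphic to $C$. It is semisimple by Lemma~\ref{lem:weyl}(i), and so it has $C_0^j$ as a quotient. Therefore $\dim_{\Q_p}\Hom_\Lambda(N',C_0)\geq j$ for every $j$. This is impossible, as $N'$ is finitely generated and $C_0$ is finite-dimensional.

Applying Lemma~\ref{lem:weyl}(ii) to the image of $N'/zN'$ in $C$ gives $\Kdim(N'/zN')\geq2$. Hence $\Kdim(N)\geq\Kdim(N')\geq3$ by Lemma~\ref{lem:endo}.
\end{proof}

\begin{cor}\label{cor:criterion}
Let $x$ and $y$ be commuting endomorphisms of a finitely generated free $\Lambda$-module $M$. Assume that:
\begin{itemize}
\item[(i)] $x$ is injective;
\item[(ii)] $y$ has infinitely many distinct eigenvalues on the spaces $\ker\bigl(x\mid\Hom_\Lambda(M,V)\bigr)$, as $V$ ranges over the representations of $G$.
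\end{itemize}
Then $\kappa(\g)\geq3$.
\end{cor}
\begin{proof}
The spaces in (ii) are the spaces $\Hom_\Lambda(M/xM,V)$, so $\Kdim(M/xM)\geq3$ by Proposition~\ref{prop:eigen}. By Lemma~\ref{lem:endo} we get $\Kdim(\Lambda)=\Kdim(M)\geq4$, and Lemma~\ref{lem:basic}(ii) completes the proof.
\end{proof}

\begin{rem}
It would not be enough to find commuting endomorphisms which are algebraically independent. Already $\Z_p[[T]]$ contains infinitely many algebraically independent elements, although its Krull dimension is two. Condition (ii) is stronger, in that it says that $y$ remains transcendental on the cokernel of $x$.
\end{rem}

\section{Constructing commuting Hecke operators}\label{sec:hecke}
In this section we construct endomorphisms satisfying the hypotheses of Corollary~\ref{cor:criterion} for $\g=\fsl_1(D)$. Viewing Hecke operators as matrices over the group ring of a compact group is familiar from the work of Lubotzky, Phillips and Sarnak~\cite{LPS}, and our module $M$ is a form of completed homology~\cite{CE}. We refer to~\cite{Vig} for the arithmetic of quaternion algebras, and to~\cite{Ser} for the tree of $\SL_2$.

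\subsection{The arithmetic data}
Let $B$ be the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$. We write $\trd$ and $\nrd$ for its reduced trace and norm, and $B_q=B\otimes\Q_q$ for a place $q$, so that $B_p=D$. Let $\bG$ be the algebraic group of elements of reduced norm one. The groups $\bG(\mathbb{R})$ and $\bG(\Q_p)$ are compact. Moreover, $\bG(\Q)$ is discrete and cocompact in $\bG(\A)$, since $B$ is a division algebra. Fix a maximal order $\mathcal{O}\subseteq B$ and identify $\mathcal{O}\otimes\Z_q$ with $\mathrm{M}_2(\Z_q)$ for each prime $q\neq p$.

Let $G$ be an open uniform subgroup of $\bG(\Q_p)$. Its Lie algebra is $\fsl_1(D)$. Set
\[
\Lambda=\Lambda_G\quad\text{and}\quad\Gamma=\bG(\Q)\cap G.
\]
The group $\Gamma$ is torsion-free and has finite index in the infinite group $\bG(\Q)$. Fix any element $\gamma\neq1$ of $\Gamma$, and set $t=\trd(\gamma)$. Since $\gamma\neq\pm1$ and $B$ is definite, we have $|t|<2$, and $K=\Q(\gamma)$ is an imaginary quadratic field. If $t$ were an integer, the relation $\gamma^2-t\gamma+1=0$ would force $\gamma$ to have finite order. Hence
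\begin{equation}\label{eq:t}
t\in\Q\setminus\Z.
\end{equation}

Call a prime $q$ \emph{good} if $q\neq p$, $\gamma\in\SL_2(\Z_q)$ and $t^2-4\in\Z_q^\times$. All but finitely many primes are good. If $q$ is good, then $K_q=K\otimes\Q_q$ is unramified over $\Q_q$ with maximal order $\Z_q[\gamma]$. We fix a good prime $\ell$ which is inert in $K$.

For a place $q$ of $\Q$, let $\eta_q\colon\Q_q^\times\to\{\pm1\}$ be the character whose kernel is the group of norms from $K_q^\times$. Any $\delta\in\bG(\Q_q)$ with $\trd(\delta)=t$ has the same separable characteristic polynomial as $\gamma$, and so has the form $b\gamma b^{-1}$ with $b\in B_q^\times$. We define
\[
\inv_q(\delta)=\eta_q(\nrd(b)).
\]
This does not depend on $b$, because the centralizer of $\gamma$ in $B_q$ is $K_q$. It is unchanged when $\delta$ is conjugated by an element of $\bG(\Q_q)$. We always have $\inv_\infty(\delta)=1$, as $\nrd$ is positive on $B_\infty^\times$. If $\delta\in\bG(\Q)$, we may take $b\in B^\times$, and Hilbert reciprocity gives
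\begin{equation}\label{eq:product}
\prod_q\inv_q(\delta)=1.
\end{equation}

\begin{lem}\label{lem:level}
For each prime $q\notin\{p,\ell\}$ there is a compact open subgroup $U_q\leq\bG(\Q_q)$, equal to $\SL_2(\Z_q)$ when $q$ is good, such that $\inv_q(\delta)=1$ for all $\delta\in U_q\gamma U_q$ with $\trd(\delta)=t$.
\end{lem}
\begin{proof}
Suppose that $q$ is good and that $\delta\in\SL_2(\Z_q)$ has trace $t$. Each of $\gamma$ and $\delta$ makes $\Z_q^2$ into a free module of rank one over the maximal order $\Z_q[T]/(T^2-tT+1)$. They are therefore conjugate under $\GL_2(\Z_q)$. Units are norms from the unramified algebra $K_q$, so $\inv_q(\delta)=1$.

Now let $q$ be one of the remaining primes. Every element of $U_q\gamma U_q$ is conjugate under $U_q$ to an element of $U_q\gamma$. It thus suffices to show that $\inv_q(\delta)=1$ for all $\delta$ of trace $t$ which are close enough to $\gamma$. For such a $\delta$ put $b=\delta-\gamma^{-1}$. Then
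\[
\delta b=(t\delta-1)-\delta(t-\gamma)=\delta\gamma-1=b\gamma.
\]
As $\delta$ tends to $\gamma$, the number $\nrd(b)$ tends to $\nrd(\gamma-\gamma^{-1})=4-t^2$, which is the norm of an element of $K^\times$. The group of norms is open in $\Q_q^\times$, so for $\delta$ close to $\gamma$ the element $b$ is invertible and $\eta_q(\nrd(b))=1$.
\end{proof}

Let $X$ be the vertex set of the Bruhat--Tits tree at $\ell$, that is, the set of homothety classes of lattices in $\Q_\ell^2$. Each vertex has $\ell+1$ neighbours. Let $o$ be the class of $\Z_\ell^2$, and define
\[
\eps(go)=(-1)^{\ord_\ell(\det g)}\quad\text{for }g\in\GL_2(\Q_\ell).
\]
The function $\eps$ is $\SL_2(\Q_\ell)$-invariant and takes opposite values on adjacent vertices. Note that $o$ is the only vertex fixed by $\gamma$. Indeed, since $\det(\gamma)=1$, a fixed vertex is the class of a $\Z_\ell[\gamma]$-lattice in the one-dimensional $K_\ell$-vector space $\Q_\ell^2$. All such lattices are homothetic, because $\Z_\ell[\gamma]$ is a discrete valuation ring with uniformizer $\ell$.

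Let $\A'$ be the ring of finite adeles away from $p$ and $\ell$. With the groups $U_q$ of Lemma~\ref{lem:level}, set
\[
U=\prod_{q\notin\{p,\ell\}}U_q\quad\text{and}\quad S=X\times\bigl(\bG(\A')/U\bigr).
\]
The group $\Gamma$ acts diagonally on $S$.

\begin{lem}\label{lem:free}
The action of $\Gamma$ on $S$ is free and has finitely many orbits.
\end{lem}
\begin{proof}
Since $\bG(\mathbb{R})$ and $\bG(\Q_p)$ are compact, the stabilizer in $\bG(\A)$ of a point of $S$ is compact and open. Its intersection with the discrete torsion-free group $\Gamma$ is therefore trivial. The group $\bG(\A)$ has two orbits on $S$. By cocompactness, each of them splits into finitely many orbits under $\bG(\Q)$, and hence under $\Gamma$.
\end{proof}

We define three $\Gamma$-equivariant endomorphisms of the free abelian group $\Z[S]$ by
\[
x(v,gU)=\sum_{v'\sim v}(v',gU),\qquad
y(v,gU)=\sum_{g'U\subseteq gU\gamma U}(v,g'U),\qquad
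\eps(v,gU)=\eps(v)\cdot(v,gU),
\]
where $v'\sim v$ denotes adjacency. They satisfy
\begin{equation}\label{eq:relations}
xy=yx,\qquad \eps y=y\eps,\qquad \eps x=-x\eps,\qquad\eps^2=1.
\end{equation}
Choose representatives $s_i=(v_i,a_iU)$, for $1\leq i\leq h$, of the $\Gamma$-orbits on $S$, with $s_1=(o,U)$. By Lemma~\ref{lem:free},
\[
M=\Lambda\otimes_{\Z[\Gamma]}\Z[S]
\]
is a free $\Lambda$-module with basis $s_1,\dots,s_h$. We use the same letters $x,y,\eps$ for the induced endomorphisms of $M$.

\subsection{Injectivity of the adjacency operator}
To verify the first hypothesis of Corollary~\ref{cor:criterion}, we compare two estimates for the kernel of $x$ at finite level. The upper estimate is a form of the fact that the Kesten--McKay law~\cite{McK} has no atom at zero. The lower one is a form of Harris's estimate for the growth of coinvariants~\cite{Har}. A comparison of this kind underlies the work of Farrell and Linnell~\cite{FL}. Here we prove both estimates directly.

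For $n\geq0$, let $k_n$ be the dimension of the kernel of $x$ on the $hp^{3n}$-dimensional vector space
\[
W_n=\Q[G/G_n]\otimes_{\Z[\Gamma]}\Z[S].
\]

\begin{lem}\label{lem:small}
We have $k_n\leq p^{3n}/2$ for all sufficiently large $n$.
\end{lem}
\begin{proof}
Let $x_r$ be the operator which replaces a vertex by the sum of the vertices at distance $r$ from it. Then
\[
x_1=x,\qquad x_2=x^2-(\ell+1),\qquad x_{r+1}=xx_r-\ell x_{r-1}\quad(r\geq2).
\]
Hence for $r\geq1$, the operator $x_{2r}$ is a polynomial in $x$ with constant term $(-1)^r(\ell+1)\ell^{r-1}$. Put
\[
P=\sum_{r=1}^{2h}(-\ell)^{-r}x_{2r}\quad\text{and}\quad\mu=2h\,\frac{\ell+1}{\ell}.
\]
Then $P$ acts on the kernel of $x$ in $W_n$ as multiplication by $\mu$. A sphere of radius $2r$ in the tree has $(\ell+1)\ell^{2r-1}$ vertices. So the diagonal entries of the matrix of $P^2$ on $\Q[S]$ are
\[
P^2(s,s)=\sum_{r=1}^{2h}\ell^{-2r}(\ell+1)\ell^{2r-1}=\mu.
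\]

The space $W_n$ has a basis consisting of the elements $g\otimes s_i$ with $g\in G/G_n$. Let $Q$ be a polynomial in $x$. Its matrix entry between $g\otimes s_i$ and $g'\otimes s_j$ is the sum of the numbers $Q(s_i,\delta s_j)$ over those $\delta\in\Gamma$ with $g\delta=g'$. This matrix is symmetric, because the matrix of $Q$ on $\Q[S]$ is symmetric and $\Gamma$-invariant. In particular, the diagonal entries of $P^2$ on $W_n$ are
\[
\sum_{\delta\in\Gamma\cap G_n}P^2(s_i,\delta s_i).
\]
As $\Gamma$ acts freely, $P^2(s_i,\delta s_i)$ is non-zero for only finitely many pairs $(i,\delta)$. For large $n$, only $\delta=1$ contributes to the sum, and so $\tr(P^2\mid W_n)=\mu hp^{3n}$. The eigenvalues of the symmetric matrix $P$ are real, and therefore $\mu^2k_n\leq\mu hp^{3n}$. The result follows since $\mu\geq2h$.
\end{proof}

\begin{prop}\label{prop:injective}
The endomorphism $x$ of $M$ is injective.
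\end{prop}
\begin{proof}
Suppose that $x(u)=0$ for some non-zero $u\in M\cong\Lambda^h$. After dividing by a power of $p$, we may assume that some coordinate $a$ of $u$ has non-zero image $\bar a$ in $\Omega_G$. The image of $\Lambda u$ in $\Q_p\otimes W_n\cong\Q_p[G/G_n]^h$ is killed by $x$. Projecting to the chosen coordinate, we obtain
\[
k_n\geq\operatorname{rank}_{\Z_p}\bigl(\Z_p[G/G_n]\,a\bigr)\geq\dim_{\F_p}\bigl(\F_p[G/G_n]\,\bar a\bigr)=p^{3n}-\dim_{\F_p}(\Omega_G/I_n),
\]
where $I_n$ is the open left ideal generated by $\bar a$ and the kernel of $\Omega_G\to\F_p[G/G_n]$.

In the notation of (I3), $I_n$ contains $g_i^{p^n}-1=(g_i-1)^{p^n}$. So the ideal $\gr(I_n)$ of $\F_p[X_1,X_2,X_3]$ contains each $X_i^{p^n}$, as well as the symbol of $\bar a$. Let $X^\alpha$ be the leading monomial of this symbol for some monomial order, and let $|\alpha|$ be its degree. The quotient by $\gr(I_n)$ is spanned by the monomials which have all exponents less than $p^n$ and are not divisible by $X^\alpha$. There are at most $|\alpha|p^{2n}$ of these. Thus $k_n\geq p^{3n}-|\alpha|p^{2n}$ for all $n$, contradicting Lemma~\ref{lem:small}.
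\end{proof}

\subsection{Eigenvalues on the kernel}
It remains to find many eigenvalues of $y$ on the kernel of $x$. They are to be expected from forms with complex multiplication by $K$, which are killed by the Hecke operator at the inert prime $\ell$. We will not construct such forms. Instead we detect the eigenvalues through the trace of $\eps y$, using an elementary case of the twisting argument of Labesse and Langlands~\cite{LL}.

For $1\leq i\leq h$, let
\[
\Delta_i=\{\delta\in\Gamma\mid\delta v_i=v_i\text{ and }a_i^{-1}\delta a_i\in U\gamma U\}.
\]
These are the elements $\delta$ for which $\delta s_i$ occurs in $y(s_i)$. Hence each $\Delta_i$ is finite, and $\gamma\in\Delta_1$.

\begin{lem}\label{lem:trace}
For every representation $V$ of $G$ we have
\[
\tr\bigl(\eps y\mid\Hom_\Lambda(M,V)\bigr)=\sum_{i=1}^h\eps(v_i)\sum_{\delta\in\Delta_i}\chi_V(\delta).
\]
\end{lem}
\begin{proof}
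Evaluation at $s_1,\dots,s_h$ identifies $\Hom_\Lambda(M,V)$ with $V^h$. The element $\eps y(s_i)$ is $\eps(v_i)$ times a sum of distinct points of $S$, each of which is uniquely of the form $\delta s_j$. The $i$th diagonal block of $\eps y$ on $V^h$ is therefore the action of $\eps(v_i)\sum_{\delta\in\Delta_i}\delta$ on $V$.
\end{proof}

The choice of $U$ was made so that the terms conjugate to $\gamma$ in this formula do not cancel.

\begin{lem}\label{lem:sign}
If some $\delta\in\Delta_i$ is conjugate to $\gamma$ in $G$, then $\eps(v_i)=1$.
\end{lem}
\begin{proof}
By hypothesis, $\trd(\delta)=t$ and $\inv_p(\delta)=1$. For every prime $q\notin\{p,\ell\}$, the element $\delta$ is conjugate under $\bG(\Q_q)$ to an element of $U_q\gamma U_q$, so $\inv_q(\delta)=1$ by Lemma~\ref{lem:level}. Since also $\inv_\infty(\delta)=1$, the product formula~\eqref{eq:product} gives $\inv_\ell(\delta)=1$.

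Write $\delta=b\gamma b^{-1}$ with $b\in\GL_2(\Q_\ell)$. Then $\det(b)$ is a norm from the unramified quadratic field extension $K_\ell$, and so has even valuation. The only vertex fixed by $\delta$ is $bo$. Hence $v_i=bo$ and $\eps(v_i)=1$.
\end{proof}

\begin{prop}\label{prop:infinite}
Let $\Sigma\subseteq\Qbar$ be the set of eigenvalues of $y$ on the spaces $\ker\bigl(x\mid\Hom_\Lambda(M,V)\bigr)$, as $V$ ranges over the representations of $G$. Then $\Sigma$ is infinite.
\end{prop}
\begin{proof}
Let $A$ be the additive subgroup of $\Qbar$ generated by $\Sigma$, and write $\Theta(V)$ for the trace in Lemma~\ref{lem:trace}. We first show that $\Theta(V)\in A$ for every $V$.

Consider the Fitting decomposition $\Hom_\Lambda(M,V)=H_0\oplus H_1$, where $x$ is nilpotent on $H_0$ and invertible on $H_1$. Both summands are stable under $y$ and $\eps$, as these commute with $x^2$. By~\eqref{eq:relations}, $x$ conjugates $\eps y$ into $-\eps y$ on $H_1$, so $\eps y$ has trace zero there. The space $H_0$ is filtered by the kernels of the powers of $x$, and each factor embeds $y$-equivariantly in $\ker(x)$. Thus all eigenvalues of $y$ on $H_0$ lie in $\Sigma$. Since $\eps$ is an involution commuting with $y$, the eigenvalues of $\eps y$ on $H_0$ lie in $\pm\Sigma$. Hence $\Theta(V)\in A$.

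The conjugacy class of $\gamma$ in $G$ is closed, and the sets $\Delta_i$ are finite. We may therefore choose $n$ such that every $\delta\in\bigcup_i\Delta_i$ which is conjugate to $\gamma$ in $G/G_n$ is already conjugate to $\gamma$ in $G$. Let $E$ be a finite extension of $\Q_p$ which splits both $D$ and $\Q_p[G/G_n]$. Write the characteristic function of the conjugacy class of $\gamma$ in $G/G_n$ as
\[
\sum_\sigma c_\sigma\chi_\sigma\quad\text{with }c_\sigma\in E,
\]
where $\sigma$ runs over the irreducible representations of $G/G_n$ over $E$. An isomorphism $D\otimes E\cong\mathrm{M}_2(E)$ gives a two-dimensional representation $V_0$ of $G$ with character $\trd$.

Let $m$ be the number of pairs $(i,\delta)$ with $\delta\in\Delta_i$ conjugate to $\gamma$ in $G$. Then $m\geq1$, since $\gamma\in\Delta_1$. Lemmas~\ref{lem:trace} and~\ref{lem:sign} give
\[
\sum_\sigma c_\sigma\,\Theta\bigl(\sigma\otimes V_0^{\otimes w}\bigr)=m\,t^w\quad\text{for all }w\geq0.
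\]
Consequently $m\Z[t]\subseteq\sum_\sigma c_\sigma A$. By~\eqref{eq:t}, the abelian group $m\Z[t]$ is not finitely generated. So $A$ is not finitely generated either, and $\Sigma$ is infinite.
\end{proof}

\section{Krull dimension and the Ardakov--Brown conjecture}\label{sec:main}
We now combine the results of the previous two sections.

\begin{thm}\label{thm:main}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g=\fsl_1(D)$. Then
\[
\lambda(\g)=2,\qquad\Kdim(\Omega_G)=3,\qquad\Kdim(\Lambda_G)=4.
\]
\end{thm}
\begin{proof}
The norm form of $D$ is anisotropic, so any two-dimensional subspace of $\g$ has an orthogonal basis $a,b$. Then $[a,b]=2ab$ is non-zero and orthogonal to both $a$ and $b$, and hence lies outside their span. Thus $\g$ has no two-dimensional subalgebra, and $\lambda(\g)=2$.

By~\eqref{eq:relations} and Propositions~\ref{prop:injective} and~\ref{prop:infinite}, the endomorphisms $x$ and $y$ of Section~\ref{sec:hecke} satisfy the hypotheses of Corollary~\ref{cor:criterion}. Hence $\kappa(\g)\geq3$. Since $\dim(\g)=3$, the remaining assertions follow from Lemma~\ref{lem:basic}.
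\end{proof}

The only three-dimensional simple Lie algebras over $\Q_p$ are $\fsl_2(\Q_p)$ and $\fsl_1(D)$. The next result therefore covers every group for which all simple factors of $\g/\rad(\g)$ have dimension three.

\begin{thm}\label{thm:dimension}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\g$, and suppose that $\g/\rad(\g)\cong\fsl_2(\Q_p)^{a}\oplus\fsl_1(D)^{e}$. Then $\Kdim(\Omega_G)=\dim(G)=\lambda(\g)+e$. The hypothesis holds whenever $\dim(G)\leq5$.
\end{thm}
\begin{proof}
There is a chain of subalgebras from $0$ to $\g$, each an ideal in the next, in which $e$ factors are isomorphic to $\fsl_1(D)$ and all other factors are one-dimensional or isomorphic to $\fsl_2(\Q_p)$. For the latter factors we have $\lambda=\dim$, and hence $\kappa=\dim$. For $\fsl_1(D)$ we have $\kappa=3$ and $\lambda=2$ by Theorem~\ref{thm:main}. Repeated use of Lemma~\ref{lem:sub}(ii) gives $\kappa(\g)\geq\dim(\g)$ and $\lambda(\g)=\dim(\g)-e$. The inequality is an equality by Lemma~\ref{lem:basic}(i).

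For the last assertion, note that a semisimple Lie algebra of dimension at most five has dimension zero or three.
\end{proof}

\section{An application to semisimple Lie algebras}\label{sec:semisimple}
In this section we use parabolic subalgebras to obtain counterexamples among simple Lie algebras of large dimension. We first need an upper bound for $\lambda$.

For a Lie algebra $\g$, let $b(\g)$ be the largest dimension of a solvable subalgebra of $\g\otimes\Qbar$. Let $s(\g)$ be the $\Q_p$-rank of $\g/\rad(\g)$, that is, the largest dimension of an abelian subalgebra of $\g/\rad(\g)$ whose adjoint action is diagonalizable over $\Q_p$.

Suppose that $\g$ is semisimple. A subalgebra $\p\subseteq\g$ is \emph{parabolic} if $\p\otimes\Qbar$ contains a Borel subalgebra. We recall two consequences of the relative theory of semisimple groups~\cite[Sections 20--21]{Bor}. First, a minimal parabolic subalgebra is joined to $\g$ by a chain of parabolic subalgebras of length $s(\g)$. Second, every proper parabolic subalgebra $\p$ satisfies $s(\p)<s(\g)$. The \emph{anisotropic kernel} of $\g$ is $\p/\rad(\p)$, for $\p$ a minimal parabolic subalgebra.

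The following lemma is a relative analogue of the formula of Burness, Liebeck and Shalev~\cite{BLS} for the length of an algebraic group over an algebraically closed field.

\begin{lem}\label{lem:length}
Every Lie algebra $\g$ satisfies $\lambda(\g)\leq b(\g)+s(\g)$.
\end{lem}
\begin{proof}
It suffices to show that $b(\h)+s(\h)<b(\g)+s(\g)$ for every proper subalgebra $\h$ of $\g$. Clearly $b(\h)\leq b(\g)$. A Levi subalgebra of $\h$ embeds in $\g/\rad(\g)$, and a split toral subalgebra of a semisimple Lie algebra is diagonalizable in every finite-dimensional representation. Hence $s(\h)\leq s(\g)$.

Suppose that $b(\h)=b(\g)$. Then $\h\otimes\Qbar$ contains a maximal solvable subalgebra of $\g\otimes\Qbar$. So $\h$ contains $\rad(\g)$, and $\h/\rad(\g)$ is a proper parabolic subalgebra of $\g/\rad(\g)$. In this case $s(\h)<s(\g)$, as required.
\end{proof}

\begin{thm}\label{thm:kernel}
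Let $G$ be a compact $p$-adic analytic group whose Lie algebra $\g$ is semisimple with anisotropic kernel $\fsl_1(D)^e$, and let $\p\subseteq\g$ be a minimal parabolic subalgebra. Then
\[
\Kdim(\Omega_G)\geq\dim(\p)+s(\g)=\lambda(\g)+e.
\]
\end{thm}
\begin{proof}
Theorem~\ref{thm:dimension} applies to $\p$, and gives $\kappa(\p)=\dim(\p)$ and $\lambda(\p)=\dim(\p)-e$. Using a chain of length $s(\g)$ from $\p$ to $\g$ together with Lemma~\ref{lem:sub}(i), we obtain
\[
\kappa(\g)\geq\dim(\p)+s(\g)\quad\text{and}\quad\lambda(\g)\geq\dim(\p)-e+s(\g).
\]
On the other hand, $b(\g)=b(\p)=\dim(\rad(\p))+2e=\dim(\p)-e$. By Lemma~\ref{lem:length}, the second inequality is therefore an equality.
\end{proof}

\begin{exa}\label{ex:slm}
Let $\g=\fsl_m(D)$ be the Lie algebra of $m\times m$ matrices over $D$ of reduced trace zero. It is an inner form of $\fsl_{2m}(\Q_p)$, and so is absolutely simple. The upper triangular matrices form a minimal parabolic subalgebra of dimension $2m(m+1)-1$. The anisotropic kernel is $\fsl_1(D)^m$, and $s(\g)=m-1$. Theorem~\ref{thm:kernel} gives
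\[
\lambda(\g)=2m^2+2m-2\quad\text{and}\quad\kappa(\g)\geq2m^2+3m-2.
\]
Thus $\kappa(\g)-\lambda(\g)\geq m$. The same theorem with $e=0$ gives $\lambda(\fsl_{2m}(\Q_p))=2m^2+3m-2$.
\end{exa}

\begin{rem}\label{rem:open}
Let $\g$ be semisimple, and let $\g^*$ be its quasi-split inner form. Theorem~\ref{thm:main} shows that $\kappa(\g)=\lambda(\g^*)$ for $\g=\fsl_1(D)$, and Example~\ref{ex:slm} shows that $\kappa(\g)\geq\lambda(\g^*)$ for $\g=\fsl_m(D)$. This suggests asking whether $\kappa(\g)=\lambda(\g^*)$ in general. For quasi-split $\g$ this is the original conjecture, which our results leave open. They also leave open the case of division algebras of larger degree, or with larger centre.
\end{rem}

\end{document}
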